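\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\hO}{\widehat\Omega}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\avg}{avg}

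\title[Vanishing Hecke eigenvalues]{Vanishing Hecke eigenvalues and weight one line bundles on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $O(p^2N^{1+\epsilon})$ newforms of level dividing $N$, in all weights together, are special at some prime and have $p$-th Hecke eigenvalue zero. For these forms this makes the count in a finiteness theorem of Calegari and Sardari effective.
\end{abstract}

\maketitle

\section{Introduction}

This paper gives a quantitative form of the theorem of Calegari and Sardari \cite{CS} that, for a fixed odd prime $p$ and a fixed level prime to $p$, only finitely many non-CM eigenforms of even weight have $a_p=0$. Their argument is by contradiction and in general it gives no bound. We show that each such form, whatever its weight, forces $p$-torsion in the coherent cohomology of one fixed Shimura curve in weight one. That torsion can then be bounded by Arakelov theory. Below we state the result, compare it with earlier work and outline the proof.

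Let $f=\sum a_n(f)q^n$ be a normalized cuspidal newform of even weight $k\geq 2$ and trivial character. We say that $f$ is \emph{special} at a prime if its local component there is a twist of the Steinberg representation. This holds at every prime which divides the level exactly once. A form which is special at some prime does not have complex multiplication.

\begin{theorem}\label{thm:main}
For each $\epsilon>0$ there is an effectively computable constant $C(\epsilon)$ with the following property. Let $p\geq 5$ be a prime and let $N$ be prime to $p$. Then there are at most
\[
C(\epsilon)\,p^2N^{1+\epsilon}
\]
newforms $f$ of trivial character, level dividing $N$ and arbitrary weight which are special at some prime and satisfy $a_p(f)=0$.
\end{theorem}

The bound is uniform in $p$, so it may be summed. For a fixed $N$ there are $\asymp W^2$ newforms of level $N$ and weight at most $W$, while $\sum_{p\leq x}p^2\ll x^3/\log x$. We obtain an average statement in the direction of Lehmer's non-vanishing question.

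\begin{corollary}
Fix a level $N$ which some prime divides exactly once. All but a proportion $O_N(1/\log W)$ of the newforms on $\Gamma_0(N)$ of weight at most $W$ have $a_p\neq 0$ for every prime $p\nmid N$ with $5\leq p\leq W^{2/3}$.
\end{corollary}

Here is what was known. In a single weight $k$, the trace formula bounds the proportion of forms with $a_p=0$ by $O(\log p/\log kN)$; see Murty and Sinha \cite{MS}. This allows the number of such forms to grow almost linearly with $k$. Calegari and Sardari use instead that $a_p=0$ makes the Galois representation at $p$ induced from $\Q_{p^2}$. Infinitely many such forms would lie in a $p$-adic family of locally induced representations. Following Ghate and Vatsal \cite{GV}, they show that such a family has complex multiplication by specializing it to weight one. We take from these papers the idea of moving to weight one along the locally induced locus, and we measure how far the family is from existing. There are three steps.
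\begin{enumerate}[(1)]
\item We construct line bundles $\cL_r$ on a Shimura curve which is uniformized at $p$. They come from algebraic line bundles of weight one, which have no cohomology in characteristic zero.
\item We show that the number of forms with $a_p=0$ is at most twice the total length of the groups $H^1(\cL_r)$.
\item We bound this length by the arithmetic Riemann--Roch theorem.
\end{enumerate}
The line bundles in (1) are related to the first covering of Drinfeld's upper half-plane, studied by Teitelbaum \cite{Tei} and Pan \cite{Pan}. That their sections modulo $p$ realize the supersingular representations is due to Junger \cite{Jun}; we prove the version that we need. Step (2) rests on Pa\v sk\=unas' description \cite{Pas} of supersingular blocks. The use of analytic torsion to control torsion cohomology in (3) is familiar from the topological setting \cite{BV}. Our arithmetic input is the height formula of Kudla--Rapoport--Yang \cite{KRY} and Yuan \cite{Yua1}.

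The theorem has two limitations. It bounds the number of forms but not their weights, so it does not give a way to list them. It also says nothing about forms which are nowhere special, such as those of level one. The special prime is used to pass to a Shimura curve, and again to exclude forms of weight one in characteristic zero.

\section{Proof of Theorem}

\subsection{The Shimura curve and construction of $\cL_r$}
Fix a prime $p\geq 5$ and a prime $q\neq p$. Choose two primes $\ell_1,\ell_2$ in $\{11,23,47,59\}$ other than $p$ and $q$. Both are inert in $\Q(i)$ and in $\Q(\sqrt{-3})$. Let $M$ be a multiple of $\ell_1\ell_2$ prime to $pq$, and put $\psi(M)=M\prod_{\ell\mid M}(1+1/\ell)$. Until the final proof, all implied constants are absolute and effective.

Let $X/\Q$ be the Shimura curve of discriminant $pq$ and level $\Gamma_0(M)$, and let $\cX$ be its moduli-theoretic model over $\Z[1/M]$. Because $\ell_1\mid M$ there are no elliptic points, and the genus $g$ of $X$ is given by
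\[
g-1=(p-1)(q-1)\psi(M)/12 .
\]
Let $\F\supset\F_{p^2}$ be a sufficiently large finite field, $\cO=W(\F)$ and $E=\cO[1/p]\subset\C_p$. It will matter that $\cO$ is unramified.

Put $G=\PGL_2(\Q_p)$ and $K_0=\PGL_2(\Z_p)$. Let $\eta$ be the character $(-1)^{v_p(\det)}$ of $G$ and $G^+$ its kernel. Let $\chi$ be the Legendre symbol of the unit part of the determinant. Choose an Eichler order $O$ of level $M$ in the definite quaternion algebra of discriminant $q$, and let $\Gamma\subset G$ be the image of $O[1/p]^\times$. This is a cocompact lattice, and $G=\Gamma G^+$. The group $\Gamma^+=\Gamma\cap G^+$ equals $\Gamma^1/\{\pm1\}$, where $\Gamma^1\subset O[1/p]^\times$ is the group of elements of norm one. It is torsion-free, and $\chi$ is trivial on it.

Let $\hO$ be Drinfeld's formal upper half-plane over $\cO$. Its special fiber $\bar\Omega$ is a union of projective lines $C_v$, indexed by the vertices of the Bruhat--Tits tree and meeting at their $\F_p$-points. The group $G^+$ has two orbits of vertices. The orbit of the vertex fixed by $K_0$ is called even and the other odd. Write $Z$ for the sum of the even components and $\omega_{\hO}$ for the dualizing sheaf. By the theorem of \v Cerednik and Drinfeld \cite{Dri2,BC}, the $p$-adic completion of $\cX_\cO$ is $\Gamma^+\backslash\hO$.

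From now on $r$ denotes an even integer with $0\leq r\leq p-1$, and $n=2(p+1)$.

\begin{proposition}\label{prop:bundles}
There is a line bundle $\cL_r$ on $\hO$, with a continuous action of $G^+$, which has degree $r$ on the even components and $p-1-r$ on the odd ones. There is an isomorphism
\begin{equation}\label{eq:power}
\cL_r^{\,n}\simeq \cK:=\omega_{\hO}^{\,p+1}\big((p-1-2r)Z\big)
\end{equation}
which is equivariant up to a character of $G^+$.
\end{proposition}

\begin{proof}
Since $\bar\Omega$ is a tree of projective lines, its line bundles are classified by their degrees on the components, and its structure sheaf has $H^0=\F$ and no higher cohomology. So line bundles on $\hO$ are also classified by their degrees, and each has automorphism group $\cO^\times$. This defines $\cL_r$. The sheaf $\omega_{\hO}$ has degree $p-1$ on every component, and $Z$ has degree $-(p+1)$ on even components and $p+1$ on odd ones. Comparing degrees gives \eqref{eq:power}.

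We first define the action on the reduction $\bar\cL_r$. On each component, identify $\bar\cL_r$ with a power of the tangent bundle, and twist the natural action by $\chi$ on the odd components. The stabilizer $I$ of a node acts on the two tangent lines there by characters $\beta$ and $\beta^{-1}$, and $\beta^{(p-1)/2}=\chi|_I$. It therefore acts on the two fibers by the same character $\beta^{r/2}=\chi\beta^{-(p-1-r)/2}$. As $G^+$ is transitive on nodes, the actions glue.

The two resulting actions on $\cK/p$ differ by a character $G^+\to\F^\times$. Twist $\cK$ by its Teichm\"uller lift, so that they agree. The group $1+p\cO$ is uniquely $n$-divisible. Hence the action of each element of $G^+$ on $\bar\cL_r$ has exactly one lift to $\cL_r$ compatible with \eqref{eq:power}, and these lifts form an action. Suppose that, over a quasi-compact open subset, an element acts trivially on $\hO$ and $\cK$ modulo $p^m$ and on $\bar\cL_r$. Then it acts there on $\cL_r/p^m$ by an $n$-th root of unity congruent to $1$, hence trivially. This proves continuity.
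\end{proof}

The irreducible $\F$-representations $\sigma$ of $K_0$ are $\Sym^r\otimes\det^{-r/2}$ and its twist by $\chi$, for $r$ as above. Let $T$ be the standard Hecke operator on the compact induction $\ind_{K_0}^G\sigma$. The quotients
\[
\pi_\sigma=(\ind_{K_0}^G\sigma)/T
\]
are admissible and absolutely irreducible, and they are all the supersingular representations of $G$ \cite{BL,Bre1}. We write $(-)^\vee$ for the Pontryagin dual.

\begin{proposition}\label{prop:sections}
Suppose that $\dim\sigma=r+1$. There is a torsion-free profinite $\cO$-module $Q_\sigma$ with a continuous action of $G$ such that
\[
Q_\sigma/p\simeq\pi_\sigma^\vee,\qquad Q_\sigma\otimes\eta\simeq Q_\sigma,\qquad
(Q_\sigma/p^m)^\Gamma\simeq H^0(\hO,\cL_r/p^m)^{\Gamma^+}\quad(m\geq1).
\]
\end{proposition}

\begin{proof}
Twisting $\cL_r$ by $\chi$ does not change the action of $\Gamma^+$. So we may assume that $\sigma=H^0(C_{v_0},\bar\cL_r)^\vee$, where $v_0$ is the vertex fixed by $K_0$. The cohomology of $\bar\cL_r$ is computed by
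\[
\prod_v H^0(C_v,\bar\cL_r)\longrightarrow\prod_{\text{nodes }e}\bar\cL_r|_e .
\]
Evaluation at any one point of $C_v$ is surjective. Working outward from $v_0$, we see that the displayed map is onto, so $H^1(\bar\Omega,\bar\cL_r)=0$. Thus $H=H^0(\hO,\cL_r)$ is torsion-free and $H/p^m=H^0(\hO,\cL_r/p^m)$. Modulo $p^m$, restriction to a quasi-compact open subset factors through its closure, which is proper, and so has finite image. These restrictions make $H$ a profinite module with a continuous action of $G^+$.

For $w$ odd, the map $H^0(C_w,\bar\cL_r)\to\bigoplus_{e\in C_w}\bar\cL_r|_e$ is injective. Its cokernel $U_w$ is the $H^1$ of a line bundle of degree $-r-2$ on $C_w$. So $U_w$ is an irreducible representation of dimension $r+1$ of the stabilizer of $w$. It follows that $(H/p)^\vee$ is the cokernel of an equivariant map
\[
t:\bigoplus_{w\text{ odd}}U_w^\vee\longrightarrow\bigoplus_{v\text{ even}}\sigma_v ,
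\]
where $\ind_{K_0}^G\sigma=\bigoplus_v\sigma_v$. The component $U_w^\vee\to\sigma_v$ of $t$ has rank one if $v$ and $w$ are adjacent, and is zero otherwise. The same is true of the component $\sigma_w\to\sigma_v$ of $T$.

Fix adjacent $v$ and $w$, with common stabilizer $I$. An $I$-equivariant map of rank one as above factors through the line of coinvariants of the source and the line of invariants of the target, for the pro-$p$ radical of $I$. So $U_w^\vee$ and $\sigma_w$ have the same dimension and the same character on their coinvariants, and they are isomorphic. Under this isomorphism $t$ and $T$ agree up to a scalar on one edge, hence on all edges. Therefore $\pi_\sigma=\Ind_{G^+}^G(H/p)^\vee$. Now take $Q_\sigma=\Ind_{G^+}^GH$. The last assertion follows from $G=\Gamma G^+$.
\end{proof}

\begin{definition}
The bundle $\cL_r$ descends to $\Gamma^+\backslash\hO$ and algebraizes to a line bundle on $\cX_\cO$, again denoted $\cL_r$. Let $L_r$ be its pullback to $X_{\C_p}$, and put
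\[
\lambda_r=\len_\cO H^1(\cX_\cO,\cL_r).
\]
\end{definition}

By \eqref{eq:power}, $L_r$ has degree $g-1$. We show next that $\lambda_r$ is finite.

\subsection{Line bundles of weight one}
To use heights we need to know the bundles $L_r$ over $\bar\Q$, together with their Galois conjugates.

\begin{proposition}\label{prop:global}
There is a set $S$ of $(p+1)/2$ line bundles on $X_{\bar\Q}$ such that:
\begin{enumerate}[(a)]
\item every embedding $\bar\Q\to\C_p$ carries $S$ onto the set of the $L_r$;
\item $H^0(X_{\bar\Q},L)=H^1(X_{\bar\Q},L)=0$ for all $L\in S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be the indefinite quaternion algebra of discriminant $pq$ and $\Pi$ the prime above $p$ of a maximal order. Let $\cM$ be the moduli stack over $\bar\Q$. It is a $\{\pm1\}$-gerbe over $X_{\bar\Q}$ and carries a universal abelian surface $A$. Since $B\otimes\bar\Q$ is a matrix algebra, the cotangent space of $A$ is the sum of two copies of a line bundle $\varpi$.

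The kernel $A[\Pi]$ is a local system of $\F_{p^2}$-lines. By strong approximation its monodromy group is $\mu_{p+1}\subset\F_{p^2}^\times$. Each character $\theta$ of $\mu_{p+1}$ thus gives a torsion line bundle $N_\theta$ on $\cM$. These $p+1$ bundles are distinct, because a non-trivial unitary character of the fundamental group of a compact Riemann surface gives a non-trivial line bundle. If $\theta(-1)=-1$, then $\varpi\otimes N_\theta$ descends to $X_{\bar\Q}$. Let $S$ be the set of these descents.

Fix an embedding into $\C_p$ and let $\Omega$ be the generic fiber of $\hO$ over $\C_p$. The uniformization identifies the analytification of $\cM$ with $[\Gamma^1\backslash\Omega]$, and it identifies $A[p^\infty]$ with Drinfeld's universal formal module. The group $\SL_2(\Q_p)$ acts on the latter, and its Lie algebra on $\Omega$ is equivariantly $\cO_\Omega(1)^{\oplus2}$ \cite{Dri2,BC}. So $\varpi$ and $N_\theta$ pull back to $\SL_2(\Q_p)$-equivariant bundles, and $\varpi^2$ pulls back to the canonical bundle. Since $\SL_2(\Q_p)$ has no non-trivial characters, the $n$-th powers of $N_\theta$ and, by \eqref{eq:power}, of $\cL_r\otimes\varpi^{-1}$ are equivariantly trivial on $\Omega$.

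An equivariant line bundle with equivariantly trivial $n$-th power determines an invariant class in $H^1_{\text{\'et}}(\Omega,\mu_n)$. The class determines the bundle, again because $\SL_2(\Q_p)$ has no characters. By \cite[\S10]{Dri1}, $H^1_{\text{\'et}}(\Omega,\mu_n)$ is the group of harmonic cochains on the tree with values in $\Z/n$. The value on an edge is the degree of a Kummer generator on the corresponding annulus. An invariant cochain takes a single value $a$ on all edges directed from even to odd, and harmonicity says that $(p+1)a=0$. So there are at most $p+1$ such bundles, and they are the $N_\theta$.

Hence $\cL_r|_\Omega\simeq\varpi\otimes N_\theta$ for some $\theta$, which is odd because $-1$ acts trivially on $\cL_r$. By \eqref{eq:power}, the cochain of $\cL_r\otimes\cL_{r'}^{-1}$ has value $\pm2(r-r')$. This is non-zero modulo $n$ if $r\neq r'$. So $r\mapsto\theta$ is injective, and counting gives (a).

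A non-zero section of some $L\in S$ gives a holomorphic automorphic form of weight one on $B^\times$ whose level is maximal at $q$. By the Jacquet--Langlands correspondence there is then a newform of weight one whose level is divisible by $q$ exactly once and whose character is unramified at $q$. For such a form $q\,a_q^2$ is a root of unity \cite[Theorem 3]{Li}. This is impossible, as $a_q$ is an algebraic integer. So $H^0=0$, and $H^1=0$ since $\deg L=g-1$.
\end{proof}

\begin{corollary}\label{cor:length}
The length $\lambda_r$ is finite. If $\dim\sigma=r+1$, then $(Q_\sigma/p^m)^\Gamma$ has length $\lambda_r$ for all large $m$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:global}, $H^0(\cX_\cO,\cL_r)=0$ and $H^1(\cX_\cO,\cL_r)$ is finite. By Proposition \ref{prop:sections},
$(Q_\sigma/p^m)^\Gamma=H^0(\cX_\cO,\cL_r/p^m)=H^1(\cX_\cO,\cL_r)[p^m]$.
\end{proof}

\subsection{Locally induced deformations}
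For $k\geq2$ even, let $n_k$ be the dimension of the kernel of $T_p$ on the $q$-new part of $S_k(\Gamma_0(qM))$. We will compare the $n_k$ with the $\lambda_r$, using two results from the $p$-adic local Langlands correspondence.

The first is due to Pa\v sk\=unas \cite[\S\S5.5--6]{Pas} and uses $p\geq5$. Let $\mathfrak C$ be the category of profinite $\cO$-modules with a continuous action of $G$ whose dual is locally admissible. It is a product of blocks. For a supersingular $\pi$, the objects all of whose irreducible subquotients are $\pi^\vee$ form a block $\mathfrak C_\pi$. Let $\check V$ be Colmez's functor \cite{Col}, made covariant on $\mathfrak C$. It commutes with twisting by $\eta$, which we also view as the unramified quadratic character of $G_{\Q_p}$. The representation $\bar\rho=\check V(\pi^\vee)$ is two-dimensional and absolutely irreducible. Let $R$ be its universal deformation ring with the appropriate fixed determinant, and $\rho^{\rm univ}$ the universal deformation. Then there is an exact $\cO$-linear equivalence $\mathbf m$ from $\mathfrak C_\pi$ to compact $R$-modules, and
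\[
\check V(Q)=\mathbf m(Q)\,\widehat\otimes_R\,\rho^{\rm univ}.
\]
In particular, if $Q$ is torsion-free and $Q/p\simeq\pi^\vee$, then $\mathbf m(Q)$ is free of rank one over $\cO$. So $Q$ defines a point $x(Q):R\to\cO$.

For the second result, put $\sigma_k=\Sym^{k-2}\cO^2\otimes\det^{1-k/2}$. Let $\Theta_k$ be the image of $\ind_{K_0}^G\sigma_k$ in $(\ind_{K_0}^G\sigma_k[1/p])/T$. Then $\Theta_k$ is a lattice. Up to twist, its completion corresponds to the crystalline representation $V_{k,0}$ with Hodge--Tate weights $0,k-1$ and trace of Frobenius zero \cite{BB,Col}, compatibly with semisimplified reduction modulo $p$ \cite{Ber}. On inertia, the reduction of $V_{k,0}$ is the sum of the $(k-1)$-st powers of the two fundamental characters of level two \cite[\S3]{Bre2}. These are distinct because $k-1$ is odd. So $\Theta_k/p$ is an absolutely irreducible supersingular representation, which we call $\pi_k$.

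\begin{proposition}\label{prop:count}
We have $\sum_k n_k\leq 2\sum_r\lambda_r$.
\end{proposition}

\begin{proof}
Fix $\sigma$ of dimension $r+1$ and put $\pi=\pi_\sigma$. There are two such $\sigma$ for each $r$, so it suffices to show that
\begin{equation}\label{eq:oneblock}
\sum_{\pi_k\simeq\pi}n_k\leq\lambda_r .
\end{equation}

For $k$ with $\pi_k\simeq\pi$, put $Q_k=\Hom_\cO(\Theta_k,\cO)$. This is torsion-free with reduction $\pi^\vee$. Multiplication by $\eta$ on a compact induction anticommutes with $T$, so $Q_k\otimes\eta\simeq Q_k$. The space $\Hom_\Gamma(\ind_{K_0}^G\sigma_k,E)$ is the space of forms of weight $k$ for the order $O$. By Jacquet--Langlands it is the $q$-new part of $S_k(\Gamma_0(qM))$, together with the constants if $k=2$. The operator $T$ acts as a non-zero multiple of $T_p$ and does not kill the constants. Since $\Theta_k$ is finitely generated over $\cO[\Gamma]$, we conclude that $Q_k^\Gamma$ has rank $n_k$.

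The representation $\mathcal A$ of $G$ on locally constant functions $\Gamma\backslash G\to E/\cO$ is admissible. Let $D$ be the $R$-module which corresponds to the component of $\mathcal A^\vee$ in $\mathfrak C_\pi$. Frobenius reciprocity gives, for $Q$ in $\mathfrak C_\pi$,
\begin{equation}\label{eq:frob}
Q^\Gamma=\Hom_G(Q^\vee,\mathcal A)=\Hom_R^{\rm cont}(D,\mathbf m(Q)).
\end{equation}
The space $\Hom_G(\pi,\mathcal A)$ is finite-dimensional, so $D$ is finitely generated.

Write $\bar\rho=\Ind\bar\xi$ with $\bar\xi:G_{\Q_{p^2}}\to\F^\times$. Fixing the determinant of $\Ind\xi$ amounts to fixing the restriction of $\xi$ to $\Q_p^\times\subset\Q_{p^2}^\times$. The pro-$p$ part of $\Q_{p^2}^\times/\Q_p^\times$ is $\Z_p$. So these lifts $\xi$ are parametrized by $\Lambda=\cO[[s]]$, and induction gives a map $R\to\Lambda$. As $\bar\xi$ differs from its conjugate, $\Ind\xi$ determines $\xi$, and the map is surjective.

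Let $Q$ be $Q_\sigma$ or one of the $Q_k$. Since $Q\otimes\eta\simeq Q$, there is an isomorphism $\check V(Q)\simeq\check V(Q)\otimes\eta$. Modulo $p$ it is a scalar multiple of $\operatorname{diag}(1,-1)$, so it is diagonalizable over $\cO$. Its eigenlines are stable under $G_{\Q_{p^2}}$ and are exchanged by the other coset. Hence $x(Q)$ factors through $\Lambda$. Let $s_\sigma$ and $s_k$ be the values of $s$ at these points. They lie in $p\cO$. The $s_k$ are pairwise distinct, since the Hodge--Tate weights at $s_k$ differ by $k-1$.

Put $D_\Lambda=D\otimes_R\Lambda$. By \eqref{eq:frob} and Corollary \ref{cor:length},
\[
\len_\cO D_\Lambda/(s-s_\sigma)=\lambda_r,\qquad \operatorname{rank}_\cO D_\Lambda/(s-s_k)=n_k .
\]
The first equality shows that $D_\Lambda$ is a torsion $\Lambda$-module whose characteristic power series $P$ satisfies
\[
v_p(P(s_\sigma))=\len D_\Lambda/(s-s_\sigma)-\len D_\Lambda[s-s_\sigma]\leq\lambda_r .
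\]
The second shows that $\prod_k(s-s_k)^{n_k}$ divides $P$. Each factor has valuation at least one at $s_\sigma$, and \eqref{eq:oneblock} follows.
\end{proof}

\subsection{Heights and torsion in weight one}
It remains to bound $\sum_r\lambda_r$. Let $K$ be a number field and $\cY$ a regular semistable model of $X_K$ over $\cO_K$. We divide arithmetic degrees and intersection numbers by $[K:\Q]$, and we write $\avg$ for the average over the complex embeddings of $K$. Give $X(\C)$ and the dualizing sheaf $\omega$ of $\cY$ the hyperbolic metric. Let $\delta$ be the sum of $\log\#k(x)$ over the singular points $x$ of the fibers, divided by $[K:\Q]$. For a hermitian line bundle $\cL$ on $\cY$, the arithmetic Riemann--Roch theorem \cite{Del,GS} states that
\begin{equation}\label{eq:ARR}
\widehat\deg\det R\Gamma(\cY,\cL)+\tfrac12\avg\log{\det}'\Delta_\cL
=\tfrac12\,\cL\cdot(\cL-\omega)+\tfrac1{12}(\omega^2+\delta)+O(g).
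\end{equation}
Here cohomology has the $L^2$-metric, and ${\det}'\Delta_\cL$ is the regularized product of the non-zero eigenvalues of $\bar\partial^*\bar\partial$. The error is an absolute constant times $g-1$. If $\cL$ has no cohomology on the generic fiber, the first term equals $-\log\#H^1(\cY,\cL)/[K:\Q]$.

\begin{lemma}\label{lem:det}
Let $L$ be a line bundle on $X(\C)$ of degree $g-1$ or $2g-2$, with a metric of constant curvature. Then $\log{\det}'\Delta_L\leq O(g)$.
\end{lemma}

\begin{proof}
The pullback of $L$ to the upper half-plane is one of two fixed hermitian line bundles. The elements other than $\pm1$ of the uniformizing group have integer traces of absolute value at least $3$. So the injectivity radius is bounded below by an absolute constant. Summing the heat kernel over the group gives
\[
\operatorname{Tr}e^{-t\Delta_L}=a/t+b+O(gt)\qquad(0<t\leq1)
\]
with $a,b=O(g)$. Let $h=\dim H^0(X,L)=O(g)$ and let $\gamma$ be Euler's constant. Then
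\[
-\log{\det}'\Delta_L=\int_0^1\Big(\operatorname{Tr}e^{-t\Delta_L}-\frac at-b\Big)\frac{dt}t-a+\gamma(b-h)+\int_1^\infty\big(\operatorname{Tr}e^{-t\Delta_L}-h\big)\frac{dt}t .
\]
The last integral is non-negative and the other terms are $O(g)$.
\end{proof}

Since $M$ is arbitrary, we avoid describing the fibers of $\cY$ above $M$. We compare $X$ instead with the Shimura curve $X_1$ of level $\Gamma_0(\ell_1\ell_2)$. The map $\varphi:X\to X_1$ is \'etale, of degree $d\leq\psi(M)$. Let $g_1$ be the genus of $X_1$ and $\cX_1$ its coarse moduli scheme over $\Z$. In each characteristic one of $\ell_1,\ell_2$ is invertible, so the objects classified have no automorphisms other than $\pm1$. Hence $\cX_1$ is regular and semistable \cite{BC,Buz}, and its dualizing sheaf $\omega_1$ has positive degree on every fibral component.

After enlarging $K$, choose $\cY$ so that $\varphi$ extends to $\cY\to\cX_1$. By blowing down, we may assume that this map contracts no exceptional curve of the first kind. Over $\Z[1/M]$, the scheme $\cY$ is then the minimal desingularization of $\cX\otimes\cO_K$. Put
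\[
\mathcal E=\log p+\log^2(qM).
\]

\begin{lemma}\label{lem:heights}
We have $\omega^2\geq-O(g\mathcal E)$ and $\omega^2+\delta\leq O(g\mathcal E)$.
\end{lemma}

\begin{proof}
We use a special case of Lenstra's bound for the different (cf.\ \cite[\S4.1]{Jav}). Consider an extension of degree $m$ of complete discrete valuation rings of characteristic zero. Suppose that the ramification index is one and that the residue fields are function fields of curves over finite fields. Then the different divides $m$. Indeed, the residue extension is simple, so there is an integral basis $1,y,\dots,y^{m-1}$. The derivative at $y$ of the minimal polynomial of $y$ has $m$ as a coordinate in this basis.

Let $\cH$ be the pullback to $\cX_1$ of the dualizing sheaf of the moduli stack of maximal level, with the hyperbolic metric. By \cite[Theorem 1.1]{Yua1}, there is an absolute constant $c_0$ such that
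\[
\frac{\cH^2}{2\deg\cH}=c_0+\sum_{\ell\in\{p,q\}}\frac{3\ell-1}{4(\ell-1)}\log\ell .
\]
By \cite[Theorem 1.1]{Yua2}, the $\cH$-height of an algebraic point differs by $O(\log pq)$ from the Faltings height of the corresponding abelian surface. The latter is bounded below by an absolute constant \cite{Fal}. We have $\omega_1=\cH+Z_1$, where $Z_1$ is the different. It is an effective vertical divisor, bounded by the divisor of an absolute constant. Both $\omega_1$ and $\cH$ have non-negative degree on fibral components, so $\omega_1^2-\cH^2=(\omega_1+\cH)\cdot Z_1=O(g_1)$. We conclude that
\begin{equation}\label{eq:base}
|\omega_1^2|\ll g_1\log pq,\qquad h_{\omega_1}(x)\geq-O(\log pq)\quad\text{for all }x\in X_1(\bar\Q).
\end{equation}

Logarithmic differentials pull back to logarithmic differentials. So $\omega=\varphi^*\omega_1+Z_2$ with $Z_2$ effective and vertical. On a fibral component $\omega$ has non-negative degree, unless the component is an exceptional curve. In that case $\omega$ has degree $-1$ and $\varphi^*\omega_1$ has degree at least $1$. Hence
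\[
\omega^2-d\,\omega_1^2=(\omega+\varphi^*\omega_1)\cdot Z_2\geq0 .
\]
As $g-1=d(g_1-1)$, the first claim follows from \eqref{eq:base}.

For the second claim, let $\cX'$ be the normalization of $\cX_1\otimes\cO_K$ in $X_K$. It is \'etale over $\cX_1\otimes\cO_K$ away from $M$. The map $\cY\to\cX'$ is an isomorphism above all points of codimension one. So the fibers of $\cX'$ are generically reduced, and its different over $\cX_1\otimes\cO_K$ divides
\[
c=\prod_{\ell\mid M}\ell^{\lfloor\log d/\log\ell\rfloor},\qquad \log c\ll\log^2M .
\]
Let $K'/K$ be finite and let $u\in H^0(\cY,\omega)\otimes\cO_{K'}$ be non-zero. Then $cu$ is a regular section of $\varphi^*\omega_1$. Let $\mu$ be the hyperbolic probability measure on $X(\C)$. Computing the self-intersection of $\varphi^*\omega_1$ with this section gives
\[
d\,\omega_1^2=h_{\varphi^*\omega_1}(\operatorname{div}cu)-(2g-2)\avg\int\log\|cu\|\,d\mu .
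\]
The vertical part of the divisor has non-negative height, and its horizontal part has degree $2g-2$. So \eqref{eq:base} and Jensen's inequality give $\avg\log\|u\|_{L^2}\geq-O(\mathcal E)$.

Let $e$ be the arithmetic degree of $H^0(\cY,\omega)$. By Zhang's absolute Siegel lemma (\cite[Theorem 5.2]{Zha}, applied to a projective space), after a finite extension this bundle has a line subbundle of degree at least $e/g-\log g$. After a further extension the subbundle has a generator $u$, and its degree is $-\avg\log\|u\|_{L^2}$. Since $\log g\ll\mathcal E$, we get $e\leq O(g\mathcal E)$. Now apply \eqref{eq:ARR} and Lemma \ref{lem:det} to $\cL=\omega$. The module $H^1(\cY,\omega)=\cO_K$ has degree $O(\log g)$, so $\omega^2+\delta\leq12e+O(g)$.
\end{proof}

\begin{proposition}\label{prop:torsion}
We have $\sum_r\lambda_r\ll p\,g\log^2(qM)$.
\end{proposition}

\begin{proof}
Take $K$ so large that every $L\in S$ is defined over $K$ and every completion $K_v$ with $v\mid p$ contains $E$. Fix $L\in S$. By \eqref{eq:power}, $L^n$ is isomorphic to the $(p+1)$-st power of the canonical bundle. Give $L$ the metric induced by such an isomorphism. For any extension $\cL$ of $L$ to $\cY$ we then have $\cL=\frac12\omega+\Phi$ as hermitian $\Q$-line bundles, where $\Phi$ is a vertical $\Q$-divisor. The number $-\Phi^2$ is a sum over the singular points of the fibers, weighted as in $\delta$. The summand is the square of the difference between the coefficients of $\Phi$ on the two branches.

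We choose the extension one place at a time. If $v\nmid p$, we twist by a vertical divisor so that the coefficients of $\Phi$ above $v$ lie in $[0,1)$. If $v\mid p$, fix an $E$-embedding $K_v\subset\C_p$. By Proposition \ref{prop:global}(a), $L$ becomes $L_r$ for a unique $r=r(L,v)$. By Hilbert's Theorem 90 the isomorphism is defined over $K_v$. Above $v$ we take for $\cL$ the pullback of $\cL_r$. By \eqref{eq:power}, up to a multiple of the fiber, $\Phi$ is there the pullback of $aZ$ with $a=(p-1-2r)/n$. So $v$ contributes to $-\Phi^2$ exactly $a^2$ times its contribution to $\delta$. Since $|a|\leq\frac12$, we have in all $-\Phi^2\leq\delta$.

Now $\cL\cdot(\cL-\omega)=\Phi^2-\omega^2/4$. By Proposition \ref{prop:global}(b), formula \eqref{eq:ARR} and the two lemmas,
\begin{align*}
\frac{\log\#H^1(\cY,\cL)}{[K:\Q]}
&\leq-\frac{\Phi^2}2+\frac{\omega^2}8-\frac{\omega^2+\delta}{12}+O(g)\\
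&\leq\frac5{12}(\omega^2+\delta)-\frac38\,\omega^2+O(g)\leq O(g\mathcal E).
\end{align*}
For $v\mid p$, the scheme $\cX\otimes\cO_{K_v}$ is semistable and so has rational singularities. By flat base change, the $v$-part of $H^1(\cY,\cL)$ therefore has order $p^{[K_v:\Q_p]\lambda_{r(L,v)}}$. For each $v$, the index $r(L,v)$ takes every value once as $L$ runs through $S$. Summing over $L$ and $v$ gives
\[
\log p\sum_r\lambda_r\ll p\,g\,\mathcal E ,
\]
and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a prime $q\mid N$ and consider the forms in the theorem which are special at $q$. Choose $\ell_1,\ell_2$ as before, and let $M$ be the least common multiple of $\ell_1\ell_2$ and the prime-to-$q$ part of $N$. Then $qM\ll N$.

Since the character of such a form $f$ is trivial, its component at $q$ is the twist of the Steinberg representation by a character of order at most two. Twisting $f$ by one of the at most four real Dirichlet characters of $q$-power conductor, we obtain a newform whose level divides $qM$ and is divisible by $q$. This newform still has $a_p=0$. So there are at most $4\sum_kn_k$ such $f$. By Propositions \ref{prop:count} and \ref{prop:torsion},
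\[
\sum_kn_k\ll p\,g\log^2(qM)\ll p^2\,q\,\psi(M)\log^2(qM)\ll_\epsilon p^2N^{1+\epsilon/2}.
\]
Summing over the $O_\epsilon(N^{\epsilon/2})$ primes $q\mid N$ proves the theorem.
\end{proof}

\begin{thebibliography}{KRY}

\bibitem[BL]{BL}
Barthel, L. and Livn\'e, R.
Irreducible modular representations of $\GL_2$ of a local field.
{\em Duke Math. J.} \textbf{75} (1994), 261--292.

\bibitem[Ber]{Ber}
Berger, L.
Repr\'esentations modulaires de $\GL_2(\Q_p)$ et repr\'esentations galoisiennes de dimension 2.
{\em Ast\'erisque} \textbf{330} (2010), 263--279.

\bibitem[BB]{BB}
Berger, L. and Breuil, C.
Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Q_p)$.
{\em Ast\'erisque} \textbf{330} (2010), 155--211.

\bibitem[BV]{BV}
Bergeron, N. and Venkatesh, A.
The asymptotic growth of torsion homology for arithmetic groups.
{\em J. Inst. Math. Jussieu} \textbf{12} (2013), 391--447.

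\bibitem[BC]{BC}
Boutot, J.-F. and Carayol, H.
Uniformisation $p$-adique des courbes de Shimura: les th\'eor\`emes de \v Cerednik et de Drinfeld.
{\em Ast\'erisque} \textbf{196--197} (1991), 45--158.

\bibitem[Bre1]{Bre1}
Breuil, C.
Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Q_p)$. I.
{\em Compositio Math.} \textbf{138} (2003), 165--188.

\bibitem[Bre2]{Bre2}
Breuil, C.
Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Q_p)$. II.
{\em J. Inst. Math. Jussieu} \textbf{2} (2003), 23--58.

\bibitem[Buz]{Buz}
Buzzard, K.
Integral models of certain Shimura curves.
{\em Duke Math. J.} \textbf{87} (1997), 591--612.

\bibitem[CS]{CS}
Calegari, F. and Talebizadeh Sardari, N.
Vanishing Fourier coefficients of Hecke eigenforms.
{\em Math. Ann.} \textbf{381} (2021), 1197--1215.

\bibitem[Col]{Col}
Colmez, P.
Repr\'esentations de $\GL_2(\Q_p)$ et $(\varphi,\Gamma)$-modules.
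{\em Ast\'erisque} \textbf{330} (2010), 281--509.

\bibitem[Del]{Del}
Deligne, P.
Le d\'eterminant de la cohomologie.
{\em Contemp. Math.} \textbf{67} (1987), 93--177.

\bibitem[Dri1]{Dri1}
Drinfeld, V. G.
Elliptic modules.
{\em Math. USSR Sb.} \textbf{23} (1974), 561--592.

\bibitem[Dri2]{Dri2}
Drinfeld, V. G.
Coverings of $p$-adic symmetric regions.
{\em Funct. Anal. Appl.} \textbf{10} (1976), 107--115.

\bibitem[Fal]{Fal}
Faltings, G.
Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern.
{\em Invent. Math.} \textbf{73} (1983), 349--366.

\bibitem[GV]{GV}
Ghate, E. and Vatsal, V.
On the local behaviour of ordinary $\Lambda$-adic representations.
{\em Ann. Inst. Fourier} \textbf{54} (2004), 2143--2162.

\bibitem[GS]{GS}
Gillet, H. and Soul\'e, C.
An arithmetic Riemann--Roch theorem.
{\em Invent. Math.} \textbf{110} (1992), 473--543.

\bibitem[Jav]{Jav}
Javanpeykar, A.
Polynomial bounds for Arakelov invariants of Belyi curves.
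{\em Algebra Number Theory} \textbf{8} (2014), 89--140.

\bibitem[Jun]{Jun}
Junger, D.
Cohomologie mod $p$ des fibr\'es en droites \'equivariants sur le demi-plan de Drinfeld.
{\em Preprint}.

\bibitem[KRY]{KRY}
Kudla, S., Rapoport, M. and Yang, T.
{\em Modular forms and special cycles on Shimura curves}.
Ann. of Math. Stud. 161, Princeton Univ. Press, 2006.

\bibitem[Li]{Li}
Li, W.-C. W.
Newforms and functional equations.
{\em Math. Ann.} \textbf{212} (1975), 285--315.

\bibitem[MS]{MS}
Murty, M. R. and Sinha, K.
Effective equidistribution of eigenvalues of Hecke operators.
{\em J. Number Theory} \textbf{129} (2009), 681--714.

\bibitem[Pan]{Pan}
Pan, L.
First covering of the Drinfel'd upper half-plane and Banach representations of $\GL_2(\Q_p)$.
{\em Algebra Number Theory} \textbf{11} (2017), 405--503.

\bibitem[Pa\v s]{Pas}
Pa\v sk\=unas, V.
The image of Colmez's Montreal functor.
{\em Publ. Math. IH\'ES} \textbf{118} (2013), 1--191.

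\bibitem[Tei]{Tei}
Teitelbaum, J.
Geometry of an \'etale covering of the $p$-adic upper half plane.
{\em Ann. Inst. Fourier} \textbf{40} (1990), 69--78.

\bibitem[Yua1]{Yua1}
Yuan, X.
Modular heights of quaternionic Shimura curves.
arXiv:2205.13995.

\bibitem[Yua2]{Yua2}
Yuan, X.
Explicit Kodaira--Spencer map over Shimura curves.
arXiv:2205.11334.

\bibitem[Zha]{Zha}
Zhang, S.
Positive line bundles on arithmetic varieties.
{\em J. Amer. Math. Soc.} \textbf{8} (1995), 187--221.

\end{thebibliography}

\end{document}
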